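\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\esslim}{\operatornamewithlimits{ess\,lim}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title{The decay law for random entropy solutions of multidimensional degenerate parabolic equations}
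\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the rate at which entropy solutions of a multidimensional degenerate parabolic equation with short-range random initial data approach their mean value. For a generic scalar conservation law in two or three space dimensions the rate is $t^{-2/5}$, from above and from below. In the plane we also obtain entropy solutions whose initial datum is white noise.
\end{abstract}

\section{Introduction}

Let $\Pi=(0,+\infty)\times\R^n$. We study in $\Pi$ the Cauchy problem
\begin{equation}\label{eq}
u_t+\div_x(\varphi(u)-a(u)\nabla_x u)=0,\qquad u(0,x)=u_0(x).
\end{equation}
The flux $\varphi:\R\to\R^n$ is locally Lipschitz. The matrix $a(u)$ is symmetric, nonnegative, measurable and locally bounded. It may degenerate, and for $a\equiv0$ we have a scalar conservation law. We denote by $A$ a primitive of $a$ and put $D^2\cdot A=\sum_{i,j}\partial_{x_i}\partial_{x_j}A_{ij}$. Write $a=\Sigma^\top\Sigma$, let $S_i$ be a primitive of the $i$-th row of $\Sigma$, and set $T_gf(u)=\int_0^u g(v)f'(v)dv$. Solutions are understood in the sense of Chen and Perthame \cite{CP1}.

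\begin{definition}
We call $u\in L^\infty(\Pi)$ an entropy solution (e.s.) of (\ref{eq}) if

(i) $\div_xS_i(u)\in L^2_{loc}(\Pi)$ and $\div_xT_gS_i(u)=g(u)\div_xS_i(u)$ for all $i$ and $g\in C^1(\R)$;

(ii) every convex $\eta\in C^2(\R)$ satisfies, in $\D'(\Pi)$,
$$
\eta(u)_t+\div_xT_{\eta'}\varphi(u)-D^2\cdot T_{\eta'}A(u)+\eta''(u)\sum_i(\div_xS_i(u))^2\le0;
$$

(iii) $u(t,\cdot)\to u_0$ in $L^1_{loc}(\R^n)$, essentially as $t\to0$.
\end{definition}

Panov \cite{Pa1} found the exact condition under which periodic e.s.\ tend to their mean value as $t\to+\infty$. Our aim is to find how fast solutions decay, in a class of data containing both periodic and disordered ones.

\begin{definition}\label{defdata}
Let $L\subset\R^n$ be a lattice with fundamental parallelepiped $P$; the sets $z+P$, $z\in L$, are called cells. A random function $u_0$ is \emph{finitely dependent} if
$$
u_0(x+z)=\Phi\bigl(x,(\omega_{z+e})_{e\in J}\bigr),\quad x\in P,\ z\in L,
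$$
where $J\subset L$ is finite, $\Phi$ is bounded and measurable, and $\omega_z$, $z\in L$, are independent identically distributed random elements. It is a \emph{shot noise} if
$$
u_0(x)=\Psi\Bigl(\sum\nolimits_i\varrho(x-y_i)\Bigr),
$$
where $\{y_i\}$ is a Poisson process of constant intensity, $\varrho\ge0$ is a bounded compactly supported $BV$ function, and $\Psi$ is bounded, Lipschitz and nondecreasing.
\end{definition}

Periodic functions and random checkerboards are finitely dependent. So is a shot noise, for any $L$; an example is the indicator of a union of balls centered at Poisson points. We put
$$
I=\frac1{|P|}\E\int_Pu_0dx,\qquad \sigma^2=\frac1{|P|}\sum_{z\in L}\Cov\Bigl(\int_Pu_0dx,\int_{z+P}u_0dx\Bigr),
$$
$$
\|v\|_r=\Bigl(\frac1{|P|}\E\int_P|v|^rdx\Bigr)^{1/r},
$$
and fix $M$ with $\sup|\Phi-I|\le M$ (respectively, $\sup|\Psi-I|\le M$). By the ergodic theorem $\|u(t)-I\|_r^r$ is almost surely the mean value of $|u(t,\cdot)-I|^r$ over $\R^n$. A nonconstant shot noise has $\sigma>0$, because its covariance function is continuous and, by the Harris--FKG inequality, nonnegative.

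The rate will depend only on the behaviour of the equation near $I$.

\begin{definition}\label{deftype}
Equation (\ref{eq}) has \emph{finite type} at $I$ if the following holds after the substitution $u\to u-I$ and some change of variables $x\to\Theta(x-ct)$, $\det\Theta\ne0$. The functions $\varphi,a$ are smooth in a punctured vicinity of $0$, and there are exponents $p_j\in(0,\infty]$, $q_j\in[0,\infty]$ with $N_j=\min(p_j,q_j)<\infty$, $j=1,\dots,n$, such that

(H1) $\varphi_j'\equiv0$ near $0$ if $p_j=\infty$, and $a_{jj}\equiv0$ near $0$ if $q_j=\infty$;

(H2) for the finite exponents, as $k\to0+$, in $C^\infty_{loc}(\R\setminus\{0\})$,
$$
\beta^k_j(w)=k^{-p_j}\varphi_j'(kw)\to\beta^0_j(w),\qquad
\alpha^k_{ij}(w)=k^{-(q_i+q_j)/2}a_{ij}(kw)\to\alpha^0_{ij}(w);
$$

(H3) on each of the half-lines $\pm w>0$, the function $\xi\cdot\beta^0(w)$ is nonconstant for $\xi\ne0$, and $\alpha^0(w)\eta\cdot\eta\not\equiv0$ for $\eta\ne0$. Here $\xi$ is indexed by the $j$ with $p_j<\infty$, and $\eta$ by the $j$ with $q_j<\infty$.
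\end{definition}

Every equation which is analytic near $I$ and satisfies the nonlinearity-diffusivity condition of \cite{Pa1} in all real directions has finite type (Lemma~\ref{lemnf}). Let
\begin{equation}\label{gamma}
\lambda_j(\gamma)=\max\Bigl(1-\gamma p_j,\frac{1-\gamma q_j}2\Bigr),\qquad\mbox{and define }\gamma>0\mbox{ by}\quad 2\gamma=\sum_{j=1}^n\lambda_j(\gamma)^+,
\end{equation}
where $s^+=\max(s,0)$. The root is unique, since the right-hand side is continuous, nonincreasing and positive near $0$. We write $\lambda_j=\lambda_j(\gamma)$ and call the $j$-th direction \emph{active} if $\lambda_j>0$, that is, $\gamma N_j<1$, and \emph{frozen} if $\lambda_j<0$. The meaning of (\ref{gamma}) is simple. An oscillation of amplitude $t^{-\gamma}$ is spread in time $t$ over a box with sides $t^{\lambda_j}$, and by the central limit theorem the average of $u_0-I$ over this box is again of size $t^{-\gamma}$.

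Our main result is the following decay law.

\begin{theorem}\label{thM}
Let equation (\ref{eq}) have finite type at $I$. Assume that either

(a) all directions are active, $u_0$ is finitely dependent, and $\sigma>0$; or

(b) one direction is frozen, the others are active, and $u_0$ is a nonconstant shot noise.

\noindent Then for every $r\in[1,\infty)$ there are $c,C>0$ such that the e.s.\ satisfies
\begin{equation}\label{law}
c\,t^{-\gamma}\le\|u(t)-I\|_r\le C\,t^{-\gamma},\qquad t\ge1.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor25}
Let $a\equiv0$, $n=2$ or $n=3$, and let $\varphi$ be smooth, with linearly independent derivatives $\varphi''(I),\dots,\varphi^{(n+1)}(I)$. Let $u_0$ be a nonconstant shot noise or, if $n=2$, any finitely dependent function with $\sigma>0$. Then
$$
c\,t^{-2/5}\le\|u(t)-I\|_r\le C\,t^{-2/5},\qquad t\ge1,\quad1\le r<\infty.
$$
\end{corollary}

Indeed, in suitable coordinates $p_j=j$. Hence $\gamma=2/5$ and $\lambda_1=3/5$, $\lambda_2=1/5$, $\lambda_3=-1/5$. The third dimension does not accelerate the decay. Theorem~\ref{thM} also gives $\gamma=n/(4+nq)$ for $u_t=\Delta(|u|^qu)$, $I=0$, in every dimension, and $\gamma=(n+1)/6$ for $u_t+uu_{x_1}=\sum_{j\ge2}u_{x_jx_j}$, $n\le4$.

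With no assumption on the directions we have the following bound.

\begin{theorem}\label{thU}
Let equation (\ref{eq}) have finite type at $I$, and let $N=\max_jN_j$, $\kappa=\min(\gamma,1/N)$. If $u_0$ is finitely dependent, then
\begin{equation}\label{upper}
\|u(t)-I\|_r\le C\,t^{-\kappa},\qquad t\ge1,\quad1\le r<\infty,
\end{equation}
where $C$ depends only on $r,I,M,L,J$ and the equation. If $u_0$ is periodic (not random) and $N>0$, one may replace $\kappa$ by $1/N$.
\end{theorem}

The last result describes the large scales in the plane.

\begin{theorem}\label{thW}
In the case $n=2$ of Corollary~\ref{cor25}, normalize the variables so that $I=0$, $\varphi_1'(u)=u+O(u^2)$, $\varphi_2'(u)=u^2+O(u^3)$, and put
$$
u^T(t,x)=T^{2/5}u(Tt,T^{3/5}x_1,T^{1/5}x_2).
$$
Every sequence $T\to\infty$ has a subsequence along which $(u^T(0,\cdot),u^T)$ converges in law to a pair $(W,U)$, the first component in the sense of finite-dimensional distributions and the second in $L^r_{loc}(\Pi)$ for all $r<\infty$. Here $W$ is Gaussian white noise on $\R^2$ of intensity $\sigma^2$, and $U$ almost surely satisfies Kruzhkov's entropy inequalities for the two-dimensional Burgers equation
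\begin{equation}\label{burg}
U_t+(U^2/2)_{x_1}+(U^3/3)_{x_2}=0.
\end{equation}
For each $\zeta\in C_0^\infty(\R^2)$ we have $\esslim_{t\to0}\E|\int U(t,x)\zeta(x)dx-W(\zeta)|^2=0$.
\end{theorem}

Decay without a rate was proved for periodic data in \cite{CF,DV,Da} (conservation laws) and \cite{CP2,Pa1} (degenerate parabolic equations), and for almost periodic data in \cite{FL}. Rates are known for integrable data \cite{SS} and for periodic problems with a stochastic flux \cite{GS}. The question for random data goes back to Burgers \cite{Bu}. For $u_t+uu_x=0$ with white noise data the rate is $t^{-1/3}$, and the statistics are known in detail \cite{Gr,AE}. That theory, like the theory of multidimensional potential Burgers turbulence \cite{BK}, rests on the Hopf--Lax formula, which has no counterpart for (\ref{eq}) when $n\ge2$. We know of no earlier decay law in the setting of Corollary~\ref{cor25}.

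Let us show that the exponent $\kappa$ in (\ref{upper}) cannot be improved, in any dimension. If $\gamma<1/N$, all directions are active and this follows from Theorem~\ref{thM}(a). Otherwise take, in the variables of Definition~\ref{deftype}, $L=\Z^n$ and $u_0=\varepsilon\sin2\pi x_j$, where $N_j=N$. Then $|u|\le\varepsilon$, and the equation shows that the time derivative of $\int_Pu\sin(2\pi x_j)dx$ is $O(\varepsilon^{N+1})$. For $\varepsilon=c\,t^{-1/N}$ with small $c$ we get $\|u(t)\|_1\ge\varepsilon/4$.

The proof of the upper bounds has two parts. First, the $L^1$-contraction and the comparison principle imply that spatial averages of $u(t)$ have Gaussian fluctuations, \emph{uniformly in time} (Lemma~\ref{lemcells}). For a shot noise this remains true of averages over arbitrarily thin boxes (Lemma~\ref{lemthin}), which is what decides the three-dimensional case. Second, at each amplitude the equation damps all oscillations shorter than the corresponding box (Proposition~\ref{proav}). The scheme is a nonlinear relative of Schonbek's Fourier splitting \cite{Sch}. The first part uses the sprinkling idea of percolation theory and a tensorization in the manner of Maurey \cite{Ma}. The second is a velocity averaging estimate \cite{LPT,TT}, which we prove by a quadratic functional in the spirit of \cite{GP}. The lower bound expresses the permanence of large eddies \cite{Sa}. It relies on a variance inequality, used much as in stochastic homogenization \cite{GO}.

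\section{Some properties of entropy solutions}

For every $u_0\in L^\infty(\R^n)$ an e.s.\ exists and obeys the maximum principle. Any two e.s.\ $u,v$ satisfy Kato's inequality
$$
((u-v)^+)_t+\div_x[\one_{u>v}(\varphi(u)-\varphi(v))]-D^2\cdot[\one_{u>v}(A(u)-A(v))]\le0;
$$
see \cite{CP1,BeK,Pa2}. The functions $\varphi,A$ are Lipschitz on the range of the solutions, so we may test this inequality with $\exp(-\varepsilon\sqrt{1+|x-x_0|^2})$. This gives uniqueness, the comparison principle, the contraction property in $L^1(\R^n)$, and the local estimate
\begin{equation}\label{local}
\int_{|x-x_0|<1}|u(t,x)-v(t,x)|dx\le Ce^{Ct}\int_{\R^n}|u_0(x)-v_0(x)|e^{-|x-x_0|}dx.
\end{equation}
As usual, (\ref{local}) for translates and the equation imply $u\in C([0,\infty);L^1_{loc})$. Estimate (\ref{local}) also shows that $u$ depends measurably on random data.

Let $u$ be periodic in $x$, let $\T$ be the corresponding torus, and denote by $\langle\cdot\rangle$ the mean over $\T$. By \cite[Section 2]{Pa1}, the mean $\langle u(t)\rangle$ is conserved, $\langle\eta(u(t))\rangle$ does not increase for convex $\eta$, and the contraction property holds in $L^1(\T)$. Denote by $-m_v\le0$ the entropy production measure of $\eta(u)=(u-v)^+$. Differentiating its definition with respect to $v$, we obtain the kinetic equation
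\begin{equation}\label{kin}
(\partial_t+\varphi'(v)\cdot\nabla_x-a(v)\cdot D^2_x)\one_{u>v}=\partial_vm_v,\qquad
m_v((t,\infty)\times\T)\le|\T|\,\langle(u(t)-v)^+\rangle.
\end{equation}

Now let $u_0$ be finitely dependent. By uniqueness the law of $u$ is invariant under shifts from $L$. Thus $\E u(t,\cdot)$ is $L$-periodic, and taking expectations in the equation shows that its mean is $I$. Let $u^z$ be the e.s.\ obtained when $\omega_z$ is replaced by an independent copy. The data change on at most $\#J$ cells, so
$$
\|u(t)-u^z(t)\|_{L^1(\R^n)}\le b:=2M|P|\,\#J.
$$

\begin{lemma}\label{lemvar}
Let $G$ be Lipschitz, and let $|\vartheta|\le1$ vanish outside a set of volume $V$. Then
$$
\Var\int\vartheta\,G(u(t))dx\le\frac V{2|P|}\,\E\Bigl(\int|G(u(t))-G(u^0(t))|dx\Bigr)^2\le\frac{V(b\Lip G)^2}{2|P|},
$$
where $u^0$ is $u^z$ for $z=0$.
\end{lemma}

\begin{proof}
Put $w_z=|G(u(t))-G(u^z(t))|$ and $W_z=\int w_zdx$. By the Efron--Stein inequality \cite[Chapter 3]{BLM} and the Cauchy--Schwarz inequality, the variance is at most
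$$
\frac12\sum_z\E\Bigl(\int|\vartheta|w_zdx\Bigr)^2\le\frac12\int\vartheta^2\sum_z\E[W_zw_z(x)]dx.
$$
The last sum is an $L$-periodic function whose integral over a cell is $\E W_0^2$. We may enlarge the set to a union of cells, and it is in this form, with $V$ the volume of that union, that the lemma is asserted and used. The first inequality follows, and the second follows from the contraction property.
\end{proof}

\section{Reduction of the problem}

The change $x\to\Theta(x-ct)$ takes e.s.\ to e.s.\ of the equation with flux $\Theta(\varphi(u)-cu)$ and diffusion matrix $\Theta a\Theta^\top$, see \cite{Pa1}. It preserves the classes of data in Definition~\ref{defdata} and the norms $\|\cdot\|_r$.

\begin{lemma}\label{lemnf}
Let $\varphi,a$ be real analytic near $I$. Assume that there is no $\xi\in\R^n\setminus\{0\}$ for which $\xi\cdot\varphi$ is affine and $a\xi\cdot\xi\equiv0$ near $I$. Then equation (\ref{eq}) has finite type at $I$.
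\end{lemma}

\begin{proof}
We may take $I=0$ and $\varphi'(0)=0$. Let $p(\xi)$ and $q(\xi)$ be the orders of vanishing at $0$ of $\xi\cdot\varphi'$ and $a\xi\cdot\xi$. The sets $\{p\ge m\}$ and $\{q\ge m\}$, $m\le\infty$, are linear subspaces, the latter because $a\ge0$. They form two flags. For any two flags there is a basis $e_1,\dots,e_n$ such that each of their members is spanned by a part of this basis. Take $e_j\cdot x$ as new coordinates and put $p_j=p(e_j)$, $q_j=q(e_j)$. Then
\begin{equation}\label{orders}
p(\xi)=\min_{\xi_j\ne0}p_j,\qquad q(\xi)=\min_{\xi_j\ne0}q_j.
\end{equation}
By assumption $N_j<\infty$, and (H1) is clear. The finite $q_j$ are even and $a_{ij}^2\le a_{ii}a_{jj}$. Hence (H2) holds, with monomials as limits. By (\ref{orders}) the polynomials $\xi\cdot\beta^0$ and $\alpha^0\eta\cdot\eta$ have the same nonzero lowest order terms as $\xi\cdot\varphi'$ and $a\eta\cdot\eta$. Since $p_j\ge1$, we get (H3).
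\end{proof}

From now on we use the variables of Definition~\ref{deftype}, so that $I=0$ and $|u|\le M$. A dilation of $x$ does not change the exponents. In Sections \ref{secpre}--\ref{seclow} we may therefore assume that $|P|=1$ and, for a shot noise, that $L=\Z^n$ and the intensity is $1$. We put $k^\infty=0$ for $0<k\le1$ and define
$$
\ell_j(t,k)=tk^{p_j}+(tk^{q_j})^{1/2},\qquad Q(t,k)=\{y\in\R^n:\ |y_j|\le\ell_j(t,k),\ j=1,\dots,n\}.
$$

The upper bounds reduce to the periodic case. For a large integer $R$ let $\T=\R^n/RL$. Take independent $\omega_z$, $z\in L/RL$, and extend them periodically. For a shot noise this amounts to using a Poisson process on $\T$. The periodized datum has the same $I$, and it can be coupled with the original one so that they agree in a ball whose radius tends to infinity with $R$. By (\ref{local}), the norms $\|u(t)\|_r=(\E\langle|u(t)|^r\rangle)^{1/r}$ of the periodized solutions converge to the original norms. It thus suffices to prove the upper bounds on an arbitrary finite time interval, for all sufficiently large $R$, with constants independent of $R$ and of the interval. We work on $\T$ in Sections \ref{secpre} and \ref{secup}.

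\section{Preliminaries}\label{secpre}

\subsection{Fluctuations of averages}

For a set $D$ that embeds in $\T$ we write $v_D(x)=|D|^{-1}\int_Dv(x+y)dy$.

\begin{lemma}\label{lemcells}
Let $u_0$ be finitely dependent, and let $D$ be a union of cells. Then for all $t\ge0$, $x\in\T$, $k>0$
$$
\Prob\bigl(|u(t)_D(x)|\ge k\bigr)\le2\exp\bigl(-k^2|D|/(2b^2)\bigr).
$$
\end{lemma}

\begin{proof}
Let $\pi$ be the law of $\omega_z$. Adjoin a symbol $*$ to its state space and set $\Phi=M$ whenever one of the arguments is $*$. Put $F=\int_{x+D}u(t)dx$. By comparison and contraction, replacing one $\omega_z$ by $*$ increases $F$, and by at most $b$.

Let $0<\theta\le2/b$, $\varepsilon=\theta b/2$, and $\pi_\varepsilon=(1-\varepsilon)\pi+\varepsilon\delta_*$. Suppose that $g$ is a function of one variable such that $Y=g(*)-g\in[0,b]$. Then $e^{-\theta Y}\le1-\theta Y+\theta^2Y^2/2\le1-\theta(1-\varepsilon)Y$, and therefore
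$$
\int e^{\theta g}d\pi\le\exp\Bigl(\theta g(*)-\theta(1-\varepsilon)\int Yd\pi\Bigr)=\exp\Bigl(\theta\int g\,d\pi_\varepsilon\Bigr).
$$
The property $g(*)-g\in[0,b]$ survives averaging over the other variables. We apply this inequality to one variable after another and find
$$
\E e^{\theta F}\le\exp(\theta\,\E_\varepsilon F),
$$
where $\E_\varepsilon$ refers to the product of the measures $\pi_\varepsilon$. The function $\E_\varepsilon u(t,\cdot)$ is $L$-periodic. Its mean is that of $\E_\varepsilon u_0$, which is at most $b\varepsilon$. Hence $\E_\varepsilon F\le b\varepsilon|D|$ and $\E e^{\theta F}\le\exp(\theta^2b^2|D|/2)$.

We may assume $k\le M\le b$. Chebyshev's inequality with $\theta=k/b^2$ bounds the upper tail. For the lower tail we give the symbol $*$ the value $-M$.
\end{proof}

In a frozen direction the boxes $Q(t,k)$ are much thinner than a cell. The next lemma shows that for a shot noise one side of the box may be ignored.

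\begin{lemma}\label{lemthin}
Let $u_0$ be a shot noise, and let $D$ be a coordinate box with sides $d_1,\dots,d_n$. Then for all $t\ge0$, $x\in\T$, $k>0$
$$
\Prob\bigl(|u(t)_D(x)|\ge k\bigr)\le2\exp(-c\,k^2d_1\cdots d_{n-1}),
$$
where $c>0$ depends only on $\Psi$ and $\varrho$.
\end{lemma}

\begin{proof}
Choose $b_1\ge M$ with the following two properties. Adding a point to the Poisson configuration $\omega$ increases $u_0$ by at most $b_1$ in $L^1(\T)$. Moving one point by a distance $s$ changes $u_0$ by at most $b_1s$ in $L^1(\T)$. By comparison and contraction, $u(t)$ has the same two properties.

We denote by $\E_\nu$ the expectation at intensity $\nu$ and put $D_zG=G(\omega+\delta_z)-G(\omega)$. For bounded functionals we use three standard identities, see \cite[Chapters 4, 19, 20]{LP}:
\begin{gather}
\E_\nu\sum_{z\in\omega}H(\omega,z)=\nu\int_\T\E_\nu H(\omega+\delta_z,z)dz,\qquad
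\partial_\nu\E_\nu G=\int_\T\E_\nu D_zG\,dz,\label{mecke}\\
\Cov_\nu(G,F)=\nu\int_0^1\int_\T\E_\nu[D_zF\cdot P_sD_zG]dzds.\label{cov}
\end{gather}
Here $P_s$ is a Markov operator preserving the Poisson law.

Let $\zeta\ge0$ be smooth on $\T$, with $\int\zeta dx=1$ and $\int_0^R\zeta(x+he_n)dh\le\rho$ for all $x$. Put
$$
F_h(\omega)=\int_\T\zeta(x+he_n)u(t,x)dx,\qquad F=F_0.
$$
We claim that every bounded functional $G$ satisfies
\begin{equation}\label{key}
|\Cov_\nu(G,F)|\le c_1\nu\int_\T\E_\nu|D_zG|dz,\qquad c_1=2b_1\rho.
\end{equation}
Shifting all the points by $se_n$ turns $F_h$ into $F_{h+s}$. Since $F_h$ is Lipschitz in the points, $\partial_hF_h$ is almost surely the sum of the derivatives of $F_h$ with respect to their last coordinates. Let $m(h)=\Cov_\nu(G,F_h)$. The mean $\E_\nu F_h$ does not depend on $h$, so the first identity in (\ref{mecke}) gives
\begin{align*}
m'(h)&=\nu\int_\T\E_\nu[G(\omega+\delta_z)\,\partial_{z_n}F_h(\omega+\delta_z)]dz\\
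&=\nu\int_\T\E_\nu[D_zG\cdot\partial_{z_n}F_h(\omega+\delta_z)]dz.
\end{align*}
In the second equality we used $\int_\T\partial_{z_n}F_h(\omega+\delta_z)dz=0$. If $\omega'$ is obtained from $\omega$ by moving one point by a distance $s$, then
$$
\int_0^R|F_h(\omega')-F_h(\omega)|dh\le\rho\,\|u(t;\omega')-u(t;\omega)\|_{L^1(\T)}\le b_1\rho s.
$$
By Fatou's lemma, $\int_0^R|\partial_{z_n}F_h(\omega+\delta_z)|dh\le b_1\rho$. Consequently
$$
\int_0^R|m'(h)|dh\le b_1\rho\,\nu\int_\T\E_\nu|D_zG|dz.
$$
The mean of $m$ over $(0,R)$ is $\Cov_\nu(G,\bar F)$, where $\bar F=R^{-1}\int_0^RF_hdh$. We have $|D_z\bar F|\le b_1\rho/R$, so by (\ref{cov}) this mean obeys the same bound. This proves (\ref{key}).

Put $Z(\theta,\nu)=\E_\nu e^{\theta F}$ for $\theta\ge0$. Since $D_ze^{\theta F}\ge0$, relations (\ref{key}) and (\ref{mecke}) yield
$$
\partial_\theta Z=Z\,\E_\nu F+\Cov_\nu(e^{\theta F},F)\le Z\,\E_\nu F+c_1\nu\,\partial_\nu Z.
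$$
By conservation of the mean, $\E_\nu F=\E_\nu u_0(0)$, and so $|\E_\nu F|\le b_1|\nu-1|$ by (\ref{mecke}). We integrate along the curve $s\mapsto(s,e^{c_1(\theta-s)})$, $0\le s\le\theta$, and obtain
$$
\log Z(\theta,1)\le b_1\theta(e^{c_1\theta}-1)\le2b_1c_1\theta^2\qquad\mbox{if }c_1\theta\le1.
$$
For $Z=\E_\nu e^{-\theta F}$ the inequality reads $\partial_\theta Z\le-Z\,\E_\nu F-c_1\nu\,\partial_\nu Z$, and the curve $(s,e^{-c_1(\theta-s)})$ leads to the same bound.

By mollification, these bounds extend to the normalized indicator $\zeta$ of $x+D$, with $\rho=(d_1\cdots d_{n-1})^{-1}$. For $k\le M$ we take $\theta=k/(4b_1c_1)$ in Chebyshev's inequality.
\end{proof}

\subsection{An averaging estimate}

This subsection is deterministic. We fix $\psi\in C_0^\infty((1,2))$ with $\psi\ge0$ and $\int\psi\,dw=1$, and put
$$
g_k(u)=\int\psi(w)\one_{u>kw}dw.
$$
Then $0\le g_k\le1$, $g_k(u)=0$ for $u\le k$, and $g_k(u)=1$ for $u\ge2k$.

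\begin{lemma}\label{lemsub}
There is $k_0\in(0,1]$ such that
$$
\epsilon(\rho):=\sup_H\int_1^2\frac{\rho^2}{H(w)^2+\rho^2}dw\to0\quad\mbox{as }\rho\to0.
$$
Here $H$ runs over the functions $\xi\cdot\beta^k-c$ and $\alpha^k\eta\cdot\eta$ with $0\le k\le k_0$, $c\in\R$, and $|\xi|,|\eta|\in[1/2,4]$.
\end{lemma}

\begin{proof}
Large values of $|c|$ are harmless, so we may take all parameters in a compact set. The limits in (H2) are homogeneous, hence analytic on $[1,2]$. By (H3), for $k=0$ every $H$ has at every point a nonzero derivative of some order $\ge0$. By compactness the order is bounded, and by (H2) the property persists for $k\le k_0$. Thus every $H$ has finitely many zeros, and the integral decreases to $0$ as $\rho\downarrow0$. It is continuous in the parameters, so Dini's theorem applies.
\end{proof}

\begin{proposition}\label{proav}
For each $\varepsilon>0$ there is $\delta>0$ such that every space-periodic e.s., whatever its lattice of periods, satisfies
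\begin{equation}\label{av}
\frac1t\int_t^{2t}\bigl\langle|g_k(u(s,\cdot+y))-g_k(u(s,\cdot))|^2\bigr\rangle ds\le\frac\varepsilon k\bigl\langle(u(t)-k)^+\bigr\rangle
\end{equation}
for all $t>0$, $0<k\le k_0$ and $y\in\delta Q(t,k)$.
\end{proposition}

\begin{proof}
Put $h=k^{-1}\langle(u(t)-k)^+\rangle$ and $f(s,x,w)=\one_{u(s,x)>kw}$, $1<w<2$. Let $\hat f(s,\xi,w)=\langle fe^{-i\xi\cdot x}\rangle$ be the Fourier coefficients of $f$. For $s\ge t$
\begin{equation}\label{pars}
\sum_\xi\int_1^2|\hat f|^2dw=\int_1^2\langle f\rangle dw\le h.
\end{equation}
By (\ref{kin}),
\begin{equation}\label{kinF}
\partial_s\hat f+\mathcal L(w,\xi)\hat f=\partial_w\hat\mu,\qquad\mathcal L(w,\xi)=i\varphi'(kw)\cdot\xi+a(kw)\xi\cdot\xi,
\end{equation}
where $\mu=k^{-1}m_{kw}dw\ge0$ has mass at most $h|\T|$ on $(t,2t)\times\T\times(1,2)$.

Take a radially nonincreasing $\chi\in C_0^\infty(\R^n)$ with $\chi(\zeta)=1$ for $|\zeta|\le1$ and $\chi(\zeta)=0$ for $|\zeta|\ge2$. For $\tau>0$ let $\Lambda_\tau$ be the diagonal matrix with entries $\ell_j(\tau,k)$, and set
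$$
\chi_\tau(\xi)=\chi(\Lambda_{\tau/2}\xi)-\chi(\Lambda_\tau\xi).
$$
The entries of $\Lambda_{\tau/2}\Lambda_\tau^{-1}$ lie in $[1/2,1/\sqrt2]$. Therefore $\chi_\tau\ge0$. As a function of $\zeta=\Lambda_\tau\xi$, it is supported in $1\le|\zeta|\le4$ and has uniformly bounded derivatives. In the same variable
$$
\tau\mathcal L(w,\xi)=i\xi'\cdot\beta^k(w)+\alpha^k(w)\eta\cdot\eta,\qquad
\xi'_j=\frac{\tau k^{p_j}}{\ell_j}\zeta_j,\quad\eta_j=\frac{(\tau k^{q_j})^{1/2}}{\ell_j}\zeta_j.
$$
Since $\xi'+\eta=\zeta$, one of the vectors $\xi',\eta$ has length in $[1/2,4]$ on the support of $\chi_\tau$.

Let $Z=\tau(\mathcal L(w,\xi)+\overline{\mathcal L(w',\xi)})$. For $\rho>0$ introduce
$$
K(\xi,w,w')=\tau\chi_\tau(\xi)\psi(w)\psi(w')\frac{\overline Z}{|Z|^2+\rho^2},
$$
$$
Y(s)=\sum_\xi\iint K\,\hat f(s,\xi,w)\overline{\hat f(s,\xi,w')}\,dwdw'.
$$
By (H2), all derivatives of $K/\tau$ in $(\zeta,w,w')$ up to any fixed order are bounded by a constant $C_\rho$ independent of $\tau$ and $k$. The $L^1(\R^n)$ norm of an inverse Fourier transform is invariant under linear changes of $\xi$. Hence the multipliers $\partial_wK$ and $\partial_{w'}K$ are convolutions with kernels of $L^1$ norm at most $C_\rho\tau$. Also $|Y|\le C_\rho\tau h$ by (\ref{pars}).

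We differentiate $Y$ using (\ref{kinF}); this is justified by mollification in $s$. As $0\le f\le1$, the two terms containing $\mu$ contribute at most $C_\rho\tau h$ over $(t,2t)$. In the remaining term
$$
\bigl(\mathcal L(w,\xi)+\overline{\mathcal L(w',\xi)}\bigr)K=\chi_\tau\psi(w)\psi(w')(1-e),\qquad e=\frac{\rho^2}{|Z|^2+\rho^2}.
$$
We have $\operatorname{Im}Z=\xi'\cdot\beta^k(w)-\xi'\cdot\beta^k(w')$ and $\operatorname{Re}Z=\alpha^k(w)\eta\cdot\eta+\alpha^k(w')\eta\cdot\eta$, a sum of nonnegative terms. By Lemma~\ref{lemsub}, on the support of $\chi_\tau$ both $\int e\,dw$ and $\int e\,dw'$ are at most $\epsilon(\rho)$. Let $\hat g=\int\psi\hat fdw$ be the Fourier coefficients of $g_k(u)$. Schur's test gives
$$
\int_t^{2t}\sum_\xi\chi_\tau|\hat g|^2ds\le C_\rho\tau h+C\epsilon(\rho)\int_t^{2t}\sum_\xi\chi_\tau\int_1^2|\hat f|^2dwds.
$$
We sum this over $\tau=2^{-i}\delta_1t$, $i\ge0$, where $0<\delta_1<1$. The functions $\chi_\tau$ add up to $1-\chi(\Lambda_{\delta_1t}\xi)$, so
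$$
\frac1t\int_t^{2t}\sum_{|\Lambda_{\delta_1t}\xi|\ge2}|\hat g|^2ds\le(2C_\rho\delta_1+C\epsilon(\rho))h.
$$
Choosing first $\rho$ and then $\delta_1$, we make the right-hand side at most $\varepsilon h/8$.

For the other frequencies and $y\in\delta Q(t,k)$ we have $|y\cdot\xi|\le2\sqrt n\,\delta/\delta_1$, because $\ell_j(t,k)\le\ell_j(\delta_1t,k)/\delta_1$. Moreover $\sum_\xi|\hat g|^2\le Ch$. For small $\delta$, (\ref{av}) follows from Parseval's identity.
\end{proof}

The function $-u$ solves an equation of the same finite type. After decreasing $k_0$, we may assume that (\ref{av}) holds for $-u$ as well.

\section{The proof of the upper bounds}\label{secup}

We prove Theorem~\ref{thU} and the upper bound in Theorem~\ref{thM}(b) together. The upper bound in case (a) is contained in Theorem~\ref{thU}. In case (b) we number the directions so that the last one is frozen, and in this section $\kappa$ then stands for $\gamma$.

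\begin{lemma}\label{lemD}
For each $\delta>0$ there are $K_1,t_0\ge1$ and $c>0$ with the following property. If $t\ge t_0$, $K_1t^{-\kappa}\le k\le k_0$, and $R$ is large, then there is a set $D\subset\delta Q(t,k)$ such that
\begin{equation}\label{conc}
\Prob\bigl(|u(s)_D(x)|\ge k/2\bigr)\le2\exp\bigl(-c(kt^\kappa)^2\bigr)\qquad\mbox{for all }s,x.
\end{equation}
\end{lemma}

\begin{proof}
Observe that $\ell_j(t,k)\ge\ell_j(t,t^{-\kappa})\ge t^{\lambda_j(\kappa)}$. In case (b) we take $D=\delta Q(t,k)$. Since $\sum_{j<n}\lambda_j=2\gamma$, estimate (\ref{conc}) follows from Lemma~\ref{lemthin}.

In the setting of Theorem~\ref{thU} we have $\ell_j\ge\min(tk^N,(tk^N)^{1/2})$. Here $tk^N\ge K_1^N$ if $N>0$, and $tk^N\ge t_0$ if $N=0$. For large $K_1,t_0$ the cells contained in $\delta Q(t,k)$ therefore fill at least half of this box. Let $D$ be their union. As $\kappa\le1/N$, all the numbers $\lambda_j(\kappa)$ are nonnegative, and
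$$
\sum_j\lambda_j(\kappa)\ge\sum_j\lambda_j(\gamma)^+=2\gamma\ge2\kappa.
$$
Thus $|D|\ge c\,t^{2\kappa}$, and Lemma~\ref{lemcells} applies.

If $u_0$ is periodic, then $u(s)_D\equiv0$. In this case we need only $\kappa\le1/N$, and the lemma holds with $\kappa=1/N$.
\end{proof}

It is enough to consider $r\ge2$. Let $K\ge1$ and $\varepsilon>0$ be constants to be chosen. Take $\delta$ from Proposition~\ref{proav} and $t,k,D$ as in Lemma~\ref{lemD}. For $s\in(t,2t)$ put
$$
d(s,x)=\frac1{|D|}\int_D|g_k(u(s,x+y))-g_k(u(s,x))|^2dy.
$$
Suppose that $u(s,x)>2k$. Then the proportion of $y\in D$ with $u(s,x+y)\le k$ is at most $d$. At these points we use the bound $u\ge-Kk-(|u|-Kk)^+$, and find
$$
u_D\ge k-(K+1)k\,d-\bigl((|u|-Kk)^+\bigr)_D.
$$
If each of the two subtracted terms is at most $k/4$, then $u_D\ge k/2$. Hence, pointwise,
$$
\one_{u>2k}\le4(K+1)d+\frac4k\bigl((|u|-Kk)^+\bigr)_D+\one_{u_D\ge k/2}.
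$$
We add the same inequality for $-u$ and average over $s$, $x$ and $\omega$. The quantity $H(t,k)=\E\langle(|u(t)|-k)^+\rangle$ does not increase in $t$. By (\ref{av}) and (\ref{conc}),
\begin{equation}\label{level}
\frac1t\int_t^{2t}\E\langle\one_{|u(s)|>2k}\rangle ds\le\frac{4(K+1)\varepsilon}kH(t,k)+\frac8kH(t,Kk)+2e^{-c(kt^\kappa)^2}.
\end{equation}

Increase $t_0$ so that $K_1t_0^{-\kappa}\le k_0$. Let $k$ run over the numbers $2^{-i}k_0\ge K_1t^{-\kappa}$, $i\ge0$. For $|u|\le M$ we have
$$
|u|^r\le(4K_1t^{-\kappa})^r+C_0\sum_kk^r\one_{|u|>2k},\qquad
\sum_kk^{r-1}(|u|-Kk)^+\le2K^{1-r}|u|^r,
$$
where $C_0=\max(4,M/k_0)^r$ does not depend on $K$ or $\varepsilon$. The second inequality also holds with $1$ in place of $K$. We multiply (\ref{level}) by $k^r$ and sum over $k$. Since $\|u(s)\|_r$ does not increase, we arrive at
$$
\|u(2t)\|_r^r\le C_0\bigl(8(K+1)\varepsilon+16K^{1-r}\bigr)\|u(t)\|_r^r+Ct^{-\kappa r},\qquad t\ge t_0.
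$$
Choose $K$, and then $\varepsilon$, so that the coefficient of $\|u(t)\|_r^r$ is at most $2^{-\kappa r-1}$. The function $y(t)=t^{\kappa r}\|u(t)\|_r^r$ then satisfies $y(2t)\le y(t)/2+C$ for $t\ge t_0$, and $y(t)\le(2t_0)^{\kappa r}M^r$ for $t\le2t_0$. Therefore $y$ is bounded, by a constant independent of $R$. Letting $R\to\infty$ completes the proof of the upper bounds.

\section{The proof of the lower bound}\label{seclow}

We return to $\R^n$. In this section $u_0$ is finitely dependent, every direction is active or frozen, and
\begin{equation}\label{mom}
\|u(s)\|_r\le C_rs^{-\gamma}\qquad\mbox{for all }s>0,\ r<\infty.
\end{equation}
By the previous section this is so in both cases of Theorem~\ref{thM}. Fix a nonzero $\zeta_0\in C_0^\infty(\R^n)$. For $t,\Gamma\ge1$ put
$$
\zeta(x)=\zeta_0\Bigl(\frac{x_1}{\Gamma t^{\lambda_1^+}},\dots,\frac{x_n}{\Gamma t^{\lambda_n^+}}\Bigr),\qquad
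X(s)=\int\zeta(x)u(s,x)dx,\qquad V=\Gamma^nt^{2\gamma}.
$$
By (\ref{gamma}), the support of $\zeta$ is covered by cells of total volume at most $CV$. We write $\sd$ for the standard deviation, which is a seminorm. The next statement shows that averages over such boxes hardly change before time $t$.

\begin{proposition}\label{properm}
For $0<\tau\le1$ we have
\begin{equation}\label{perm}
\sd(X(\tau t)-X(0))\le C\,\Gamma^{-1/2}V^{1/2},
\end{equation}
with $C$ independent of $t,\Gamma,\tau$. If all directions are active, the right-hand side can be multiplied by $\tau^{\varepsilon_0}$ for some $\varepsilon_0>0$.
\end{proposition}

\begin{proof}
Let $G$ be Lipschitz with $|G'(u)|\le C|u|^p$ on $[-M,M]$, where $0\le p<\infty$. Let $|\vartheta|\le1$ vanish outside the support of $\zeta$. We first show that, for every $\varepsilon>0$ and $0<s\le t$,
\begin{equation}\label{flux}
\sd\int\vartheta\,G(u(s))dx\le C_\varepsilon V^{1/2}(\mu s^{-\gamma})^p,
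\end{equation}
where one may take either $\mu=(Vs^{-2\gamma})^\varepsilon$ or, if $s\ge1$, $\mu=s^\varepsilon$. In both cases $\mu\ge1$.

Put $k=\mu s^{-\gamma}$ and write $G=G_1+G_2$, where $G_1(u)=G(\max(-k,\min(u,k)))$. On $[-M,M]$ we have $\Lip G_1\le Ck^p$, so Lemma~\ref{lemvar} gives (\ref{flux}) for $G_1$. Next, $|G_2(u)|\le Ck^{p+1}(|u|/k)^r$ for every $r\ge p+1$. By (\ref{mom}),
$$
\|G_2(u(s))\|_2\le C_rk^ps^{-\gamma}\mu^{1-r}.
$$
For the first choice of $\mu$ we have $V^{1/2}s^{-\gamma}=\mu^{1/(2\varepsilon)}$. The Cauchy--Schwarz inequality then gives, for large $r$,
$$
\sd\int\vartheta\,G_2(u(s))dx\le CV\|G_2(u(s))\|_2\le CV^{1/2}k^p.
$$
For the second choice we use (\ref{local}). It implies that $\int_{|x|>C's}|u(s)-u^0(s)|dx\le Ce^{-s}$ for a suitable constant $C'$. Since $u^0$ has the law of $u$, for large $r$
$$
\Bigl[\E\Bigl(\int|G_2(u(s))-G_2(u^0(s))|dx\Bigr)^2\Bigr]^{1/2}\le Cs^n\|G_2(u(s))\|_2+Ce^{-s}\le Ck^p,
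$$
and Lemma~\ref{lemvar} applies again. This proves (\ref{flux}).

By the equation,
$$
X(\tau t)-X(0)=\int_0^{\tau t}\int\Bigl(\sum_j\zeta_{x_j}\varphi_j(u)+\sum_{i,j}\zeta_{x_ix_j}A_{ij}(u)\Bigr)dxds.
$$
Each term has the form $C\Gamma^{-1}t^{-\lambda}\int_0^{\tau t}\int\vartheta\,G(u)dxds$, where
$$
\lambda=\lambda_j^+,\ \ p=p_j\qquad\mbox{or}\qquad\lambda=\lambda_i^++\lambda_j^+,\ \ p=(q_i+q_j)/2.
$$
By (H1) and (H2), $|G'(u)|\le C|u|^{p'}$ on $[-M,M]$ for every finite $p'\in[0,p]$. By (\ref{gamma}), $1-\gamma p\le\lambda$. If $\lambda=0$, this inequality is strict, since the directions involved are then frozen.

Suppose that $\lambda>0$. We apply (\ref{flux}) with the exponent $p'=(1-\lambda)^+/\gamma\le p$ and the first choice $\mu=(\Gamma^n(t/s)^{2\gamma})^\varepsilon$. As $\gamma p'<1$, for small $\varepsilon$
$$
\int_0^{\tau t}(\mu s^{-\gamma})^{p'}ds=\Gamma^{n\varepsilon p'}t^{1-\gamma p'}\int_0^\tau s^{-\gamma p'(1+2\varepsilon)}ds\le C\Gamma^{1/2}t^\lambda\tau^{\varepsilon_0}.
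$$
Suppose that $\lambda=0$. We take a finite $p'\le p$ with $\gamma p'>1$ and the second choice of $\mu$. For small $\varepsilon$ the integral $\int_1^\infty s^{(\varepsilon-\gamma)p'}ds$ converges. The times $s\le1$ are covered directly by Lemma~\ref{lemvar}. Summing all the terms, we obtain both assertions.
\end{proof}

We can now finish the proof of Theorem~\ref{thM}. The function $\zeta$ oscillates by $O(1/\Gamma)$ on each cell, and $u_0$ is finitely dependent. Hence
$$
\Var X(0)=V\Bigl(\sigma^2\int\zeta_0^2dx+o(1)\Bigr)\qquad\mbox{as }\Gamma\to\infty,
$$
uniformly in $t\ge1$. Since $\sigma>0$, by (\ref{perm}) we can fix $\Gamma$ so large that $\Var X(t)\ge cV$ for all $t\ge1$. On the other hand, $\Var X(t)\le\E X(t)^2\le CV^2\|u(t)\|_2^2$. Therefore
$$
\|u(t)\|_2\ge cV^{-1/2}\ge c't^{-\gamma}.
$$
H\"older's inequality $\|u\|_2^3\le\|u\|_1\|u\|_4^2$ and (\ref{mom}) give the same bound for $\|u(t)\|_1$, and hence for every $r\ge1$. The proof is complete.

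\section{White noise as initial data}

Here we prove Theorem~\ref{thW}. Both directions are active and $\gamma=2/5$. By (\ref{mom}), for every compact set $\mathcal K\subset\Pi$ and every $r<\infty$, the quantities $\E\int_{\mathcal K}|u^T|^rdtdx$ are bounded as $T\to\infty$. The function $u^T$ is an e.s.\ of a conservation law with flux $\varphi^T$, where
$$
(\varphi^T)'(v)=\bigl(T^{2/5}\varphi_1'(T^{-2/5}v),\,T^{4/5}\varphi_2'(T^{-2/5}v)\bigr)\to(v,v^2)
$$
locally uniformly. On the range of $u^T$ we have $|(\varphi^T)'(v)|\le C(|v|+v^2)$.

To prove tightness we use the identity $\int_0^\infty g_k(v)dk=c\,v^+$, where $c=\int\psi(w)dw/w$. Fix $\eta\in(0,1)$, take $v=u(s,x)$ with $t<s<2t$, and split the integral at $k=\eta t^{-\gamma}$ and $k=t^{-\gamma}/\eta$. The first part is at most $\eta t^{-\gamma}$. The last part is at most $\eta t^\gamma v^2$, and so has $\|\cdot\|_1$-norm at most $C\eta t^{-\gamma}$. To the middle part we apply Proposition~\ref{proav} with $\varepsilon=\eta^5$, after taking expectations and letting $R\to\infty$. We treat $-u$ in the same way and find, for large $t$,
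$$
\frac1t\int_t^{2t}\|u(s,\cdot+y)-u(s,\cdot)\|_1ds\le C\eta\,t^{-\gamma},\qquad y\in\delta Q(t,\eta t^{-\gamma}).
$$
This box has sides $c_\eta t^{3/5}$ and $c_\eta'\,t^{1/5}$. Consequently
$$
\lim_{y\to0}\limsup_{T\to\infty}\E\int_{\mathcal K}|u^T(t,x+y)-u^T(t,x)|dtdx=0.
$$
Thus $u^T$ is close in mean to its mollification in $x$, uniformly for large $T$. By the equation and the moment bounds, for a fixed mollifier these mollifications have bounded expected $W^{1,1}_{loc}(\Pi)$ seminorms. Hence any sequence $u^T$, $T\to\infty$, is tight in $L^1_{loc}(\Pi)$ and, by the moment bounds, in every $L^r_{loc}(\Pi)$.

For $\zeta_0\in C_0^\infty(\R^2)$, in the notation of Section~\ref{seclow} with $t=T$ and $\Gamma=1$,
$$
\int\zeta_0(x)u^T(\tau,x)dx=T^{-2/5}X(\tau T).
$$
The function $\E u(s,\cdot)$ is bounded and $L$-periodic with mean zero, so $\E X(s)\to0$ as $T\to\infty$, uniformly in $s$. By the central limit theorem for finitely dependent variables, $u^T(0,\cdot)$ converges in law to $W$. By Proposition~\ref{properm},
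\begin{equation}\label{trace}
\E\Bigl|\int\zeta_0\,(u^T(\tau,\cdot)-u^T(0,\cdot))dx\Bigr|^2\le C\tau^{2\varepsilon_0}+o(1),\qquad0<\tau\le1.
\end{equation}

We extract a subsequence along which $u^T$ and the values of $u^T(0,\cdot)$ on a countable dense set of test functions converge jointly in law. By Skorokhod's theorem we may assume that they converge almost surely. The entropy fluxes grow at most cubically, so Kruzhkov's inequalities pass to the limit and give those for (\ref{burg}). By Fatou's lemma, (\ref{trace}) passes to the limit for almost every $\tau$. This is the required initial condition, and Theorem~\ref{thW} is proved.

\begin{remark}
Two questions remain open. We do not prove that the law of $U$ is independent of the subsequence and of the initial law. We also do not determine the exact rate for a shot noise when some $\lambda_j$ vanishes or when two directions are frozen, as for a generic conservation law with $n\ge4$. For such a conservation law Theorem~\ref{thU} gives the upper bound $t^{-1/n}$, while Section~\ref{seclow} shows that the norms $\|u(t)-I\|_r$ cannot all be $o(t^{-2/5})$.
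\end{remark}

\begin{thebibliography}{99}
\bibitem{AE} M. Avellaneda, W. E, Statistical properties of shocks in Burgers turbulence, Comm. Math. Phys. 172 (1995), 13--38.
\bibitem{BK} J. Bec, K. Khanin, Burgers turbulence, Phys. Rep. 447 (2007), 1--66.
\bibitem{BeK} M. Bendahmane, K. H. Karlsen, Renormalized entropy solutions for quasi-linear anisotropic degenerate parabolic equations, SIAM J. Math. Anal. 36 (2004), 405--422.
\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart, Concentration Inequalities, Oxford University Press, 2013.
\bibitem{Bu} J. M. Burgers, The Nonlinear Diffusion Equation, Reidel, 1974.
\bibitem{CF} G.-Q. Chen, H. Frid, Decay of entropy solutions of nonlinear conservation laws, Arch. Ration. Mech. Anal. 146 (1999), 95--127.
\bibitem{CP1} G.-Q. Chen, B. Perthame, Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003), 645--668.
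\bibitem{CP2} G.-Q. Chen, B. Perthame, Large-time behavior of periodic entropy solutions to anisotropic degenerate parabolic-hyperbolic equations, Proc. Amer. Math. Soc. 137 (2009), 3003--3011.
\bibitem{Da} C. M. Dafermos, Long time behavior of periodic solutions to scalar conservation laws in several space dimensions, SIAM J. Math. Anal. 45 (2013), 2064--2070.
\bibitem{DV} A. Debussche, J. Vovelle, Long-time behavior in scalar conservation laws, Differential Integral Equations 22 (2009), 225--238.
\bibitem{FL} H. Frid, Y. Li, Asymptotic decay of Besicovitch almost periodic entropy solutions to anisotropic degenerate parabolic-hyperbolic equations, arXiv:1806.05439.
\bibitem{GS} B. Gess, P. E. Souganidis, Stochastic non-isotropic degenerate parabolic-hyperbolic equations, Stochastic Process. Appl. 127 (2017), 2961--3004.
\bibitem{GO} A. Gloria, F. Otto, An optimal variance estimate in stochastic homogenization of discrete elliptic equations, Ann. Probab. 39 (2011), 779--856.
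\bibitem{GP} F. Golse, B. Perthame, Optimal regularizing effect for scalar conservation laws, Rev. Mat. Iberoam. 29 (2013), 1477--1504.
\bibitem{Gr} P. Groeneboom, Brownian motion with a parabolic drift and Airy functions, Probab. Theory Related Fields 81 (1989), 79--109.
\bibitem{LP} G. Last, M. Penrose, Lectures on the Poisson Process, Cambridge University Press, 2017.
\bibitem{LPT} P.-L. Lions, B. Perthame, E. Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations, J. Amer. Math. Soc. 7 (1994), 169--191.
\bibitem{Ma} B. Maurey, Some deviation inequalities, Geom. Funct. Anal. 1 (1991), 188--197.
\bibitem{Pa1} E. Yu. Panov, Decay of periodic entropy solutions to degenerate nonlinear parabolic equations, arXiv:1901.05036.
\bibitem{Pa2} E. Yu. Panov, On some properties of entropy solutions of degenerate non-linear anisotropic parabolic equations, arXiv:2004.07830.
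\bibitem{Sa} P. G. Saffman, The large-scale structure of homogeneous turbulence, J. Fluid Mech. 27 (1967), 581--593.
\bibitem{Sch} M. E. Schonbek, $L^2$ decay for weak solutions of the Navier--Stokes equations, Arch. Ration. Mech. Anal. 88 (1985), 209--222.
\bibitem{SS} D. Serre, L. Silvestre, Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates, Arch. Ration. Mech. Anal. 234 (2019), 1391--1411.
\bibitem{TT} E. Tadmor, T. Tao, Velocity averaging, kinetic formulations, and regularizing effects in quasi-linear PDEs, Comm. Pure Appl. Math. 60 (2007), 1488--1521.
\end{thebibliography}

\end{document}
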